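\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}\newcommand{\cY}{\mathcal Y}
\newcommand{\Ex}{\mathbb E}\renewcommand{\Pr}{\mathbb P}
\newcommand{\RR}{\mathbb R}\newcommand{\TT}{\mathbb T}
\newcommand{\eps}{\varepsilon}\newcommand{\one}{\mathbf 1}
\newcommand{\Ent}{\operatorname{Ent}}\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Cov}{\operatorname{Cov}}

\title{Large deviations of local structure at the critical density}
\author{Claude}
\date{Autonomous unpublished manuscript}

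\begin{document}

\begin{abstract}
We prove a large deviation principle for the local structure of the hypergraph of copies of a strictly $2$-balanced graph $H$ in $G(n,p)$, throughout the critical regime $p=\Theta(n^{-1/m_2(H)})$. It gives the logarithmic probability of every prescribed local limit. We also determine the lower tail of every increasing local statistic, extending recent results on the number of copies of $H$.

Our main technical result applies to random induced subhypergraphs of any hypergraph with small codegrees. It implies that site percolation on high-degree expanders with small codegrees obeys the large deviation principle that Bordenave and Caputo found for sparse Erd\H{o}s--R\'enyi graphs.
\end{abstract}

\maketitle

\section{Introduction}

When $p=c/\sqrt n$, the number of triangles containing a given edge of $G(n,p)$ is roughly Poisson with mean $c^2$, and the triangles near this edge are arranged like a Galton--Watson tree. This paper determines how unlikely it is that they are arranged in any other prescribed way. The best known instance of this question asks for no triangles at all. One may just as well ask that few edges lie in triangles, or that nearly all edges lie in exactly three.

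General answers to questions of this kind are known at the two ends of the range of densities. For constant $p$, Chatterjee and Varadhan~\cite{CV} proved a large deviation principle for the graph limit of $G(n,p)$. For $p=c/n$, Bordenave and Caputo~\cite{BC} proved one for its local limit. In between, work has concentrated on subgraph counts; see~\cite{CD,HMS} for the upper tail. The lower tail of the number of copies of $H$ changes character at $p=n^{-1/m_2(H)}$. Well above this density, Kozma and Samotij~\cite{KS} showed that it is governed by the cheapest product measure with few copies. Well below it, for strictly $2$-balanced $H$, it is Poisson~\cite{JW}.

The critical regime was understood only recently. Jenssen, Perkins, Potukuchi, and Simkin first treated a part of it~\cite{JPPS1,JPPS2}. Kwan and Pham~\cite{KP} then found a variational formula for the lower tail in the entire regime, and the formula for the probability of having no copies was obtained independently in~\cite{JPPS3}. These formulas add a Poisson cost to the entropic cost of a product measure. They describe one statistic, the total number of copies. Our aim is to describe all local statistics at once. The answer combines the graph limits of~\cite{CV} with the entropy of~\cite{BC}.

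\subsection{New results}\label{sec:new}

We begin with a special case in which the answer is explicit. The event in question is neither increasing nor decreasing.

\begin{thm}\label{thm:regular}
Let $k\ge2$ be an integer, let $0<c\le\sqrt k$, and put $p=c/\sqrt n$ and $M=p\binom n2$. Let $\mathcal E_\eps$ be the event that $G(n,p)$ has $(1\pm\eps)M$ edges, none of which lies in more than $k$ triangles and at most $\eps M$ of which lie in fewer than $k$. Then, as $n\to\infty$ and then $\eps\to0$,
\[
-\frac1M\log\Pr(\mathcal E_\eps)=\log k!+\frac{c^2\tau-(k-2)\log\tau-k\log(c^2k^2)+2k}{3}+o(1),
\]
where $\tau=\max\{1,(k-2)/c^2\}$.
\end{thm}

For $k\ge3$, there is thus a phase transition at $c^2=k-2$. Below it, an optimal strategy places all the edges on only $\tau^{-1/3}n$ vertices.

The general statement needs some definitions. All hypergraphs are $r$-uniform, for a fixed $r\ge2$. A \emph{cycle} of length $\ell\ge2$ consists of distinct edges $e_1,\dots,e_\ell$ for which there are distinct vertices $v_i\in e_i\cap e_{i+1}$, with indices modulo $\ell$. A \emph{tree} is a connected hypergraph without cycles. For a vertex $v$ of a hypergraph $\cG$, let $B_h(\cG,v)$ be the hypergraph rooted at $v$ and formed by the edges that contain a vertex at distance less than $h$ from $v$. Given a normalisation $M$, the \emph{census} $\chi_h(\cG)$ is the vector, indexed by isomorphism classes of finite rooted hypergraphs, with entries
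\[
\chi_h(\cG)_T\coloneqq\frac1M\,\big|\{v:B_h(\cG,v)\cong T\}\big|.
\]
If $\rho$ is a finite measure on rooted, connected, locally finite hypergraphs, then $\rho_h$ denotes its image under $B_h$. All norms are $\ell^1$-norms.

Fix $h\ge1$. Following~\cite{BC}, we encode neighbourhoods by labels. A \emph{type} is a rooted tree of depth at most $h$, up to isomorphism. A \emph{pattern} $a$ on an $r$-set $e$ assigns to each $w\in e$ a rooted tree $t_w$ of depth at most $h-1$. Its \emph{label} $a_v$ at $v\in e$ is the pair consisting of $t_v$ and the multiset $\{t_w:w\in e\setminus v\}$. In a hypergraph $\cG$ without cycles of length at most $2h$, every vertex $v$ has a \emph{true type} $B_h(\cG,v)$, and every edge $e$ has a \emph{true pattern}, given by $t_w=B_{h-1}(\cG-e,w)$. For a type $T$, let $k_T(\alpha)$ be the number of edges at the root whose true pattern in $T$ has label $\alpha$ at the root. We write $k!=\prod_\alpha k(\alpha)!$ for vectors $k$.

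Let $H$ be a \emph{strictly $2$-balanced} graph. That is, $H$ has $r\ge3$ edges and no isolated vertices, and every proper subgraph $H'$ with at least two edges satisfies
\[
\frac{e_{H'}-1}{v_{H'}-2}<\frac{r-1}{v_H-2}\eqqcolon m_2(H).
\]
Let $p=cn^{-1/m_2(H)}$ for a constant $c>0$, and let $M=p\binom n2$. Let $\cG$ be the hypergraph whose vertices are the edges of $G(n,p)$ and whose edges are the copies of $H$. Its average degree tends to $d\coloneqq2rc^{r-1}/|\Aut(H)|$.

A \emph{step profile} consists of a symmetric function $W_T\ge0$ on $[0,1]^2$ for each type $T$ and a function $P_a\ge0$ on $[0,1]^{V(H)}$ for each pattern $a$ on $E(H)$. All but finitely many of these vanish, and all are constant on the boxes of a partition of $[0,1]$ into finitely many intervals. We require that $P_a(z)$ is invariant under the simultaneous action of $\Aut(H)$ on $a$ and $z$ and that, for every label $\alpha$,
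\[
m_\alpha(s,t)\coloneqq\sum_Tk_T(\alpha)W_T(s,t)=\frac1{2r}\sum_{(i,j):\,ij\in E(H)}\ \sum_{a:\,a_{ij}=\alpha}\int P_a(z)\big|_{z_i=s,\,z_j=t},
\]
where the integral is over the remaining coordinates. With $W=\sum_TW_T$, the \emph{cost} of the step profile is
\begin{multline}\label{eq:stepcost}
1+\sum_T\int W_T\big(\log(k_T!\,W_T)-1\big)+\frac dr\int\prod_{ij\in E(H)}W(z_i,z_j)\\
+\frac1r\sum_a\int P_a\bigg(\log\frac{P_a}{d\prod_{ij\in E(H)}m_{a_{ij}}(z_i,z_j)}+r-1\bigg).
\end{multline}
Let $\Phi_h(y)$ be the infimum of the costs of step profiles with $\int W_T=y_T$ for all $T$. It is infinite if there is no such profile, and in particular unless $y$ is supported on finitely many types. Finally, let
\begin{equation}\label{eq:rate}
I(\rho)\coloneqq\sup_{h\ge1}\ \sup_{\eps>0}\ \inf\big\{\Phi_h(y):\|y-\rho_h\|<\eps\big\}.
\end{equation}

\begin{thm}\label{thm:ldp}
For every strictly $2$-balanced $H$, every $c>0$, and every $\rho$,
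\[
\lim_{h\to\infty}\ \lim_{\eps\to0}\ \limsup_{n\to\infty}\ \frac1M\log\Pr\big(\|\chi_h(\cG)-\rho_h\|<\eps\big)=-I(\rho),
\]
and the same holds with $\liminf$ in place of $\limsup$.
\end{thm}

In standard terminology, this is a weak large deviation principle in the topology of local convergence. Exponential tightness fails, already for triangles. Indeed, joining one vertex of $G(n,p)$ to all the others has probability $e^{-o(M)}$, and it makes almost every vertex of $\cG$ adjacent to a vertex of degree $\Theta(\sqrt n)$. Such structures are of no use for lower tails, and there we get a complete answer. Call a function $\phi$ on finite rooted hypergraphs \emph{increasing} if $\phi(T)\le\phi(T')$ whenever $T\subseteq T'$.

\begin{thm}\label{thm:lower}
In the same setting, let $\phi\ge0$ be increasing and let $X=\sum_v\phi(B_h(\cG,v))$. Then, for every $t>0$,
\[
\lim_{n\to\infty}\frac1M\log\Pr(X\le tM)=-\inf\Big\{\Phi_h(y):\sum_T\phi(T)y_T<t\Big\}.
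\]
\end{thm}

The number of copies of $H$, treated in~\cite{KP}, corresponds to $h=1$ and $\phi=\deg/r$. Other examples are the number of edges that lie in at least $k$ copies, the number of edges whose component in $\cG$ has size at least $k$, and the number of edges that survive $h$ rounds of deleting all edges lying in fewer than $k$ copies.

Our method does not rely on symmetry. Our last application is to site percolation on expanders, whose typical behaviour was studied in~\cite{Kri}. Here $r=2$, a label $\alpha$ is an ordered pair of trees, and $\bar\alpha$ denotes the reversed pair. For $y\ge0$ supported on finitely many types, let $m_\alpha=\sum_Tk_T(\alpha)y_T$. If $m_\alpha=m_{\bar\alpha}$ for all $\alpha$, put
\begin{equation}\label{eq:BC}
\Phi_h(y)\coloneqq1+\sum_Ty_T\big(\log(k_T!\,y_T)-1\big)+\frac c2\|y\|^2-\frac12\sum_\alpha m_\alpha\big(\log(cm_\alpha)-1\big).
\end{equation}
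For all other $y$, put $\Phi_h(y)\coloneqq\infty$. When $\|y\|=1$, this is the expression obtained in~\cite{BC} for $G(n,c/n)$.

\begin{thm}\label{thm:expander}
Consider a sequence of $\Delta$-regular graphs on $n$ vertices, with $\Delta\to\infty$, in which all codegrees and all adjacency eigenvalues but the largest are $o(\Delta)$ in absolute value. Let $\cG$ be the subgraph induced by retaining each vertex independently with probability $p=c/\Delta$, and let $M=pn$. Then $M^{-1}\sum_v\delta_{(\cG,v)}$ satisfies the full large deviation principle with speed $M$ and the good rate function given by~\eqref{eq:rate} and~\eqref{eq:BC}.
\end{thm}

\subsection{The main technical result}

Let $\cH=\cH_n$ be a sequence of hypergraphs with vertex sets $V$, let $R$ be the $p$-random subset of $V$, and let $M=p|V|$. Write $\Delta_j$ for the largest number of edges containing a given $j$-set. Write $\Gamma$ for the maximum, over $v\ne w$, of the number of $(r-1)$-sets $B$ such that both $B\cup v$ and $B\cup w$ are edges. We call $(\cH,p)$ \emph{tree-like} if $p^{r-1}\Delta_1\le K$ for a constant $K$ and
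\[
\xi\coloneqq\max\Big\{p,\ 1/M,\ p^{r-1}\Gamma,\ \max_{2\le j\le r-1}p^{r-j}\Delta_j\Big\}\to0.
\]
These are essentially the assumptions of~\cite{JPPS3}. They also hold for $k$-term arithmetic progressions in $\{1,\dots,n\}$ when $k\ge3$ and $p=cn^{-1/(k-1)}$.

Fix integers $h\ge1$ and $D\ge0$, and let $\cT=\cT(h,D)$ be the finite set of types with maximum degree at most $D$. A set $S\subseteq V$ is \emph{tame} if $\cH[S]$ has maximum degree at most $D$ and no cycle of length at most $2h$. We abbreviate $\chi_h(\cH[S])$ to $\chi_h(S)$.

Given numbers $\mu_v(T)\ge0$, for $v\in V$ and $T\in\cT$, and $\pi_e(a)\ge0$, for $e\in\cH$ and patterns $a$ on $e$, let
\[
q_v\coloneqq\sum_T\mu_v(T),\quad q_e\coloneqq\prod_{v\in e}q_v,\quad m_v(\alpha)\coloneqq\sum_Tk_T(\alpha)\mu_v(T),\quad b_v(\alpha)\coloneqq\sum_{e\ni v}\sum_{a:\,a_v=\alpha}\pi_e(a).
\]
We call $(\mu,\pi)$ a \emph{profile} if $b_v=m_v$ for all $v$. It is \emph{$L$-bounded} if all $q_v\le Lp$ and all $\pi_e(a)\le Lp^r$. Its census is $\chi(\mu)\coloneqq M^{-1}\sum_v\mu_v$ and its \emph{cost} is
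\begin{equation}\label{eq:cost}
\cI(\mu,\pi)\coloneqq M+\sum_{v,T}\mu_v(T)\Big(\log\frac{k_T!\,\mu_v(T)}p-1\Big)+\sum_eq_e+\sum_{e,a}\pi_e(a)\Big(\log\frac{\pi_e(a)}{\prod_{v\in e}m_v(a_v)}+r-1\Big).
\end{equation}

\begin{thm}\label{thm:main}
Suppose that $(\cH,p)$ is tree-like and that $F\colon\RR^{\cT}\to(-\infty,0]$ is a fixed Lipschitz function. Then
\begin{equation}\label{eq:main}
\log\Ex\Big[e^{MF(\chi_h(R))}\one\{R\text{ is tame}\}\Big]=\sup_{(\mu,\pi)}\big\{MF(\chi(\mu))-\cI(\mu,\pi)\big\}+o(M),
\end{equation}
where the supremum is over all profiles. For some constant $L$, it may be restricted to $L$-bounded profiles.
\end{thm}

The case $D=0$, $F=0$ is the main theorem of~\cite{JPPS3}. Tameness is a mild restriction: when $D$ is large, it is extremely likely that deleting a few vertices makes $R$ tame (Lemma~\ref{lem:prune}).

\begin{remark}
Let $\theta(x\,|\,y)\coloneqq x\log(x/y)-x+y\ge0$. When $h=1$, a type is a degree, there is only one label, and the cost of a profile equals
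\[
\sum_v\theta(q_v\,|\,p)+\sum_e\theta(\pi_e\,|\,q_e)+\sum_vq_v\,D_{KL}\big(\mu_v/q_v\,\big\|\,\mathrm{Poisson}(m_v/q_v)\big).
\]
The first sum is the mean-field cost of~\cite{KS} and the second is the Poisson cost of~\cite{JPPS3,KP}. The third is the price of arranging the edges in a non-Poisson way. We solve the resulting variational problems only in Theorems~\ref{thm:regular} and~\ref{thm:expander}. Even for triangle-freeness, the solution in~\cite{KP} is computer-assisted.
\end{remark}

\subsection{Organisation of the paper}

Section~\ref{sec:outline} outlines the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:prelim} develops the tools that its two halves share. The upper bound is proved in Section~\ref{sec:upper} and the lower bound in Section~\ref{sec:low}. Theorems~\ref{thm:regular}--\ref{thm:expander} are derived in Section~\ref{sec:apps}.

\section{Proof outline}\label{sec:outline}

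The proof in~\cite{BC} counts the ways to pair up labelled half-edges in a configuration model. Here the edges carry no randomness, as they are determined by the vertices. We therefore build $R$ one vertex at a time, in a random order. A vertex declares its final type on arrival. From then on it has \emph{vacancies}, which are the labelled edges it has promised but does not yet have. A later vertex may enter only if all the edges it creates fill vacancies.

Given a profile, we write down an explicit probability for each such move, see~\eqref{eq:rule}. This growth rule has two properties. First, the product of the probabilities along any history telescopes, and its expected logarithm gives the cost~\eqref{eq:cost}. Second, if the edges that a candidate vertex $v$ would create form a suitable Poisson process, then $v$ enters with type $T$ with probability $\mu_v(T)$.

For the lower bound, we run the rule. For the upper bound, we use it to predict a sample from the tilted measure, which bounds the entropy of that measure. This requires the Poisson property under the tilted measure, and we obtain it by conditioning on a small random set of vertices, as in~\cite{KS}. The argument of~\cite{KS} uses Harris's inequality to keep all conditional marginals of order $p$. We have no monotonicity, and conditioning on exact types could make marginals much larger. We get around this by conditioning on \emph{noisy} types.

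Revealing coordinates in a random order to bound entropy goes back to Radhakrishnan~\cite{Rad}. The plan of combining this with conditioning, and of matching it with a guided greedy process, was carried out for independent sets in~\cite{JPPS3}. The new ingredients are the growth rule with vacancies and the noisy conditioning.

\section{Preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim}--\ref{sec:low}, implicit constants may depend on $r$, $K$, $h$, $D$, and $F$. Write $\Ent$ for entropy and $I_p(S)$ for the Kullback--Leibler divergence of a random set $S$ from the $p$-random set. If $\Ex|S|=O(M)$, then
\begin{equation}\label{eq:Ip}
I_p(S)=-\Ent(S)+\Ex|S|\log(1/p)+M+o(M).
\end{equation}
Let $Z$ be the expectation in~\eqref{eq:main}. By the Gibbs variational principle, every random tame set $S$ satisfies
\begin{equation}\label{eq:gibbs}
\log Z\ge M\,\Ex F(\chi_h(S))-I_p(S).
\end{equation}
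Equality holds for the \emph{tilted} law, whose density with respect to the $p$-random set is $Z^{-1}e^{MF(\chi_h(S))}\one\{S\text{ is tame}\}$.

\subsection{Small configurations}

\begin{lemma}\label{lem:count}
For every $v\in V$, the sum of $p^{|V(\cC)|-1}$ over all connected $\cC\subseteq\cH$ that contain $v$ and have at most $\ell$ edges is $O_\ell(1)$. Those $\cC$ that are not trees contribute $O_\ell(\xi)$.
\end{lemma}

\begin{proof}
Order the edges of $\cC$ so that each contains an \emph{old} vertex, meaning $v$ or a vertex of an earlier edge. Summing over the choice of an edge with $j$ old vertices gives a factor $O_\ell(p^{r-j}\Delta_j)$. This is always $O_\ell(1)$, and it is $O_\ell(\xi)$ if $2\le j\le r-1$.

If $\cC$ is not a tree, consider the first edge $f$ with $j\ge2$. We are done unless $j=r$. In that case, let $e$ be the last edge that introduces a vertex of $f$, and say it introduces $i$ of them. If $i\le r-2$, move $f$ to just before $e$, where it has $r-i\in\{2,\dots,r-1\}$ old vertices. If $i=r-1$, then $e=B\cup w$ and $f=B\cup w'$ for distinct vertices $w,w'$ that are old when $e$ is added. Summing over $e$ and $f$ together then gives a factor $O_\ell(p^{r-1}\Gamma)$.
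\end{proof}

\subsection{Subprofiles}

We call $(\mu,\pi)$ a \emph{subprofile} if $b_v\le m_v$ for all $v$. Its \emph{deficiency} is $\sum_v\|m_v-b_v\|$. Cost, census, and boundedness are defined as for profiles. Let $\cA$ be the set of labels $\alpha$ with $k_T(\alpha)>0$ for some $T\in\cT$. In a subprofile, only patterns with all their labels in $\cA$ can have positive weight.

\begin{lemma}\label{lem:cont}
Fix $L$, $C$, and $\eps>0$.
\begin{enumerate}
\item Every $L$-bounded subprofile has cost $O_L(M)$. There is a $\delta>0$ such that the costs of two $L$-bounded subprofiles at distance at most $\delta M$ differ by at most $\eps M$.
\item Every subprofile of cost at most $CM$ has $\sum_vq_v=O_C(M)$. It is within distance $\eps M$ of an $O_{C,\eps}(1)$-bounded subprofile whose cost is larger by at most $\eps M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The cost has the form
\[
\sum_vp\,G(\mu_v/p,b_v/p)+\sum_eq_e+\sum_{e,a}\pi_e(a)\log\big(\pi_e(a)/p^r\big)
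\]
for a fixed continuous function $G$. The middle sum is $O_L(1)$-Lipschitz, as $p^{r-1}\Delta_1\le K$. For the other two, use uniform continuity on compact sets and $p^re(\cH)=O(M)$.

(2) Let $A$ be the number of patterns on an edge that use only trees of maximum degree at most $D$. Rearranging~\eqref{eq:cost} gives
\[
\cI(\mu,\pi)=\sum_v\theta(q_v\,|\,p)+\sum_{e,a}\theta\big(\pi_e(a)\,|\,q_e/A\big)+\sum_v\Psi(\mu_v,b_v),
\]
where
\[
\Psi(\mu,b)=\sum_T\mu(T)\log\frac{k_T!\,\mu(T)}q+\sum_\alpha b(\alpha)\Big(\log\frac q{m(\alpha)}+1-\frac{\log A}r\Big).
\]
On the cone $\{\mu\ge0,\ 0\le b\le m\}$, the function $\Psi$ is continuous and homogeneous of degree one. Hence $|\Psi|=O(q)$, and $|\Psi(x)-\Psi(x')|\le\delta\|x\|+O_\delta(\|x-x'\|)$ for every $\delta>0$. Since $\theta$ is superlinear, it follows that $\sum_vq_v$ and both $\theta$-sums are $O_C(M)$.

For a large $J$, call $v$ heavy if $q_v>Jp$, and call $(e,a)$ heavy if $\pi_e(a)>Jq_e$. Set $\mu_v$ to zero at heavy vertices. Set $\pi_e(a)$ to zero if $(e,a)$ is heavy or $e$ contains a heavy vertex. The result is an $O_J(1)$-bounded subprofile at distance $O_C(M/\log J)$ from the original one. No $\theta$-term increases, and the $\Psi$-sum changes by at most $\eps M$ when $J$ is large.
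\end{proof}

\subsection{The growth rule}

Let $(\mu,\pi)$ be obtained from an $L$-bounded subprofile by adding $\eta p$ to every $\mu_v(T)$, where $0<\eta<1/2$. We call this \emph{padding}. For $u\in[0,1]$ and $\alpha\in\cA$, put
\[
o_v(\alpha,u)\coloneqq m_v(\alpha)-u^{r-1}b_v(\alpha)\ge\eta p
\qquad\text{and}\qquad
\Lambda_v\coloneqq\sum_{e\ni v}\prod_{w\in e\setminus v}q_w.
\]

A \emph{state} consists of a tame set $S$, a declared type $T_w\in\cT$ for each $w\in S$, and a pattern $a^e$ with labels in $\cA$ on each edge of $\cH[S]$, such that the \emph{vacancies}
\[
i_w(\alpha)\coloneqq k_{T_w}(\alpha)-\big|\{e\in\cH[S]:w\in e,\ a^e_w=\alpha\}\big|
\]
are nonnegative. Suppose that $v\notin S$ and that $S\cup v$ is tame. Let $E$ be the set of edges of $\cH[S\cup v]$ that contain $v$; any two of them meet only in $v$. A \emph{move} adds $v$ to the state, with a type $T$ and patterns $(a^e)_{e\in E}$. Let $j(\alpha)$ be the number of $e\in E$ with $a^e_v=\alpha$, so that $j\le k_T$. The \emph{weight} of the move at time $u$ is
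\begin{equation}\label{eq:rule}
\lambda\coloneqq\mu_v(T)\,e^{u^{r-1}\Lambda_v}\,\frac{k_T!}{(k_T-j)!}\ \prod_\alpha\Big(\frac{o_v(\alpha,u)}{m_v(\alpha)}\Big)^{k_T(\alpha)}\ \prod_{e\in E}\frac{\pi_e(a^e)\prod_{w\in e\setminus v}i_w(a^e_w)}{\prod_{w\in e}o_w(a^e_w,u)}.
\end{equation}
Let $\bar\lambda_v$ be the total weight of the moves that add $v$, which is zero if $S\cup v$ is not tame. We always have $\bar\lambda_v\le Cp$ for some $C=C(L,\eta)$.

To state the telescoping property, define
\begin{align*}
\sigma_v(T,u)&\coloneqq\log\frac{k_T!\,\mu_v(T)}p+u^{r-1}\Lambda_v+\sum_\alpha k_T(\alpha)\log\frac{o_v(\alpha,u)}{m_v(\alpha)},\\
\sigma_e(a,u)&\coloneqq\log\frac{\pi_e(a)}{\prod_{w\in e}o_w(a_w,u)},
\end{align*}
and note that $\sigma_v=O_L(\log(1/\eta))$.

\begin{lemma}\label{lem:tele}
Suppose that a state is built from the empty one, where $v$ enters at time $U_v$ by a move of weight $\lambda_v>0$. Let $U_e=\max_{v\in e}U_v$ and let $i_v$ be the final vacancies. Then
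\begin{equation}\label{eq:tele}
\sum_{v\in S}\log\frac{\lambda_v}p=\sum_{v\in S}\sigma_v(T_v,U_v)+\sum_{e\in\cH[S]}\sigma_e(a^e,U_e)-\sum_{v\in S}\log i_v!.
\end{equation}
Moreover,
\begin{multline}\label{eq:action}
\sum_{v,T}\int_0^1\mu_v(T)\sigma_v(T,u)\,du+\sum_{e,a}\int_0^1ru^{r-1}\pi_e(a)\sigma_e(a,u)\,du\\
=\cI(\mu,\pi)-M+\sum_vq_v+\sum_{v,\alpha}\big(m_v(\alpha)-b_v(\alpha)\big)\log\Big(1-\frac{b_v(\alpha)}{m_v(\alpha)}\Big).
\end{multline}
\end{lemma}

\begin{proof}
The factor $k_T!/(k_T-j)!$ in the move that adds $v$ and the factors $i_v(\cdot)$ in later moves multiply to $k_{T_v}!/i_v!$. This proves~\eqref{eq:tele}.

Since $\sum_vq_v\Lambda_v=r\sum_eq_e$, the left-hand side of~\eqref{eq:action} equals
\[
\sum_{v,T}\mu\log\frac{k_T!\,\mu}p+\sum_eq_e+\sum_{e,a}\pi\log\frac{\pi}{\prod m}+\sum_{v,\alpha}\int_0^1(m-ru^{r-1}b)\log\frac om\,du.
\]
As $m-ru^{r-1}b$ is the derivative of $u\cdot o$, integration by parts shows that the last integral is $(m-b)\log(1-b/m)+(1-1/r)b$. Finally, $\sum b=r\sum\pi$.
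\end{proof}

For the second property, suppose that the edges in $E$, together with the types and vacancies of their other vertices, form a Poisson process with intensity $\prod_{w\in e\setminus v}g_w(T_w,i_w)$, for some functions $g_w\ge0$. Here we treat distinct points of the process as edges meeting only in $v$, and we ignore cycles. Put
\[
\hat q_w\coloneqq\sum_{T,i}g_w(T,i),\quad\hat o_w(\alpha)\coloneqq\sum_{T,i}g_w(T,i)\,i(\alpha),\quad\hat b_v(\alpha)\coloneqq\sum_{e\ni v}\sum_{a:\,a_v=\alpha}\pi_e(a)\prod_{w\in e\setminus v}\frac{\hat o_w(a_w)}{o_w(a_w,u)}.
\]
Summing over the configurations with $j(\alpha)$ edges of label $\alpha$ gives a factor $(\hat b_v(\alpha)/o_v(\alpha,u))^{j(\alpha)}/j(\alpha)!$ for each $\alpha$. Hence the expected total weight of the moves with given $T$ and $j$ is
\begin{equation}\label{eq:beta}
\beta_v(T,j)\coloneqq\exp\Big(u^{r-1}\Lambda_v-\sum_{e\ni v}\prod_{w\in e\setminus v}\hat q_w\Big)\,\mu_v(T)\prod_\alpha\binom{k_T(\alpha)}{j(\alpha)}\frac{\hat b_v(\alpha)^{j(\alpha)}\,o_v(\alpha,u)^{k_T(\alpha)-j(\alpha)}}{m_v(\alpha)^{k_T(\alpha)}}.
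\end{equation}

\section{The upper bound}\label{sec:upper}

Throughout this section, $R$ has the tilted law, so that equality holds in~\eqref{eq:gibbs}. Let $T_v$ be the true type of $v$ in $\cH[R]$, and let $Y_v(T)=\one\{v\in R,\ T_v=T\}$.

\subsection{Noisy conditioning}

Give each $v\in R$, independently, a \emph{noisy type} $\tilde T_v$. With probability $1/2$ it equals $T_v$, and otherwise it is uniform in $\cT$. Let $t=\lfloor\log(1/\xi)\rfloor$ and $\tau=t^{-2}$. Let $Q_1,\dots,Q_{t+1}$ be $\tau$-random subsets of $V$, independent of each other and of everything else. Let $\cF_s$ be generated by $Q_1,\dots,Q_s$, by the set $R\cap Q_{\le s}$, where $Q_{\le s}=Q_1\cup\dots\cup Q_s$, and by the noisy types of the vertices in this set.

\begin{claim}\label{clm:spread}
There is a constant $L$ such that $\Pr(A\subseteq R\mid\cF_s)\le(Lp)^{|A|}$ for all $s\ge0$ and all $A\subseteq V\setminus Q_{\le s}$.
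\end{claim}

\begin{proof}
Deleting a vertex $v\notin Q_{\le s}$ from a tame set leaves it tame and changes $O(1)$ true types. This changes $MF(\chi_h)$ by $O(1)$. It changes the likelihood of the observed noisy types by a factor of at most $(|\cT|+1)^{O(1)}$. Hence $\Pr(v\in R\mid R\setminus v,\cF_s)\le Lp$, and the claim follows by induction on $|A|$.
\end{proof}

Let $\mu^s_v(T)=\Ex[Y_v(T)\mid\cF_s]$. Given all the sets $Q_i$, this is a martingale in $s$, and it is at most $Lp$ for as long as $v\notin Q_{\le s}$. Its increments are orthogonal, so there is a deterministic $s\in\{1,\dots,t\}$ with
\begin{equation}\label{eq:incr}
\sum_{v,T}\Ex\Big[\one\{v\notin Q_{\le s+1}\}\big(\mu_v^{s+1}(T)-\mu_v^s(T)\big)^2\Big]=O(pM/t).
\end{equation}
Fix this $s$ and write $\cF=\cF_s$ and $Q=Q_{\le s}$. Note that $\Ex|R\cap Q|=O(M/t)=o(M)$.

For $w\notin Q$, define
\[
\hat Y_w(T)\coloneqq\tau^{-1}\,\one\{w\in R\cap Q_{s+1}\}\,\big(2\cdot\one\{\tilde T_w=T\}-1/|\cT|\big).
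\]
Given $R$ and $\cF$, the vectors $\hat Y_w$ are independent and have means $Y_w$. Their entries are at most $2/\tau$ in absolute value. The analogous estimators built from $Q_1$ are $\cF$-measurable, and their sum estimates $M\chi_h(R)$ with mean squared error $O(M/\tau^2)=o(M^2)$. Therefore
\begin{equation}\label{eq:conc}
\Ex\big\|\chi_h(R)-\Ex[\chi_h(R)\mid\cF]\big\|=o(1).
\end{equation}

\subsection{The key lemma}

An \emph{$\ell$-star} consists of a centre $x$ and a sequence of $\ell$ edges that contain $x$ and are otherwise disjoint. Its other $N=\ell(r-1)$ vertices are its \emph{leaves}, which we list in some fixed way as $w_1,\dots,w_N$. Given $\cF$, the leaves of a typical star are nearly independent.

\begin{lemma}\label{lem:key}
For every fixed $\ell$ and all $T^1,\dots,T^N\in\cT$,
\[
\Ex\sum p\,\bigg|\Ex\Big[\prod_{i=1}^NY_{w_i}(T^i)\Bigm|\cF\Big]-\prod_{i=1}^N\mu^s_{w_i}(T^i)\bigg|=o(M),
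\]
where the sum is over all $\ell$-stars in $\cH[V\setminus Q]$.
\end{lemma}

\begin{proof}
We suppress the types from the notation. By telescoping and Claim~\ref{clm:spread}, it is enough to show that, for each $i\le N$,
\begin{equation}\label{eq:cov}
\Ex\sum p^{N-i+1}\,\big|\Cov\big(Y_{w_i},\,Y_{w_1}\cdots Y_{w_{i-1}}\mid\cF\big)\big|=o(M).
\end{equation}
For $v\notin Q$, let
\[
X_v\coloneqq\sum\pm\,p^{N-i+1}\,\hat Y_{w_1}\cdots\hat Y_{w_{i-1}},
\]
where the sum is over the stars with $w_i=v$ and each sign is that of the corresponding covariance. For $v\in Q$, let $X_v=0$. The left-hand side of~\eqref{eq:cov} equals $\sum_v\Ex[(Y_v-\mu_v^s)X_v]$. The event $v\notin Q_{s+1}$ is independent of $(Y_v,\mu^s_v,X_v)$, and $X_v$ is $\cF_{s+1}$-measurable. By~\eqref{eq:incr} and the Cauchy--Schwarz inequality, this sum is therefore
\[
\frac1{1-\tau}\sum_v\Ex\big[\one\{v\notin Q_{\le s+1}\}(\mu_v^{s+1}-\mu_v^s)X_v\big]\le O\big(\sqrt{pM/t}\big)\cdot\Big(\sum_v\Ex X_v^2\Big)^{1/2}.
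\]
It remains to prove that $\Ex X_v^2=O_\ell(1)$, since the bound is then $O_\ell(M/\sqrt t)$.

Consider two stars with $w_i=v$, and let $J$ and $J'$ be the sets of their first $i-1$ leaves. By Claim~\ref{clm:spread}, this pair contributes at most
\[
O_\ell\big(\tau^{-2|J\cap J'|}\,p^{2N-|J\cap J'|}\big)
\]
to $\Ex[X_v^2\mid\cF]$. There are $O_\ell(p^{-N})$ stars containing $v$, so the pairs with $J\cap J'=\emptyset$ contribute $O_\ell(1)$.

Suppose that $J\cap J'\ne\emptyset$, and let $\cC$ be the union of the two stars. If they share a vertex outside $(J\cap J')\cup v$, then $2N-|J\cap J'|\ge|V(\cC)|$. Otherwise, $2N-|J\cap J'|=|V(\cC)|-1$ and neither centre lies in the other star. The stars then share no edge but at least two vertices, so $\cC$ is not a tree. By Lemma~\ref{lem:count}, both cases together contribute $O_\ell(\tau^{-2N}\xi)=o(1)$.
\end{proof}

\subsection{The argument}

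For $v\notin Q$, let $\mu^\circ_v=\mu_v^s$. For $e\subseteq V\setminus Q$, let $\pi_e(a)$ be the probability, given $\cF$, that $e$ is an edge of $\cH[R]$ with true pattern $a$. Set all other entries to zero. Then $(\mu^\circ,\pi)$ is a subprofile. Define $(\mu',\pi')$ in the same way, but using true types and patterns in $\cH[R\setminus Q]$. This is a profile. Both are $O(1)$-bounded, by Claim~\ref{clm:spread}. Deleting $R\cap Q$ affects $O(|R\cap Q|)$ types and patterns, so their expected distance is $o(M)$. In particular, the expected deficiency of $(\mu^\circ,\pi)$ is $o(M)$ and, by~\eqref{eq:conc},
\begin{equation}\label{eq:F}
\Ex F(\chi_h(R))=\Ex F(\chi(\mu'))+o(1).
\end{equation}
We will show that
\begin{equation}\label{eq:goal}
I_p(R)\ge\Ex\,\cI(\mu',\pi')-o(M).
\end{equation}
Together with~\eqref{eq:F} and equality in~\eqref{eq:gibbs}, this proves the upper bound in Theorem~\ref{thm:main}, with the supremum restricted to $O(1)$-bounded profiles.

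Condition on $Q_1,\dots,Q_s$. By the chain rule, $I_p(R)$ is at least the conditional divergence of $R\setminus Q$ given $R\cap Q$. Conditioning also on the noisy types of $R\cap Q$ increases this by at most their entropy, which is $o(M)$. Thus
\begin{equation}\label{eq:chain}
I_p(R)\ge-\Ent(R\setminus Q\mid\cF)+\Ex|R\setminus Q|\log(1/p)+M-o(M).
\end{equation}

Fix a small $\eta$ and pad $(\mu^\circ,\pi)$ to get $(\mu,\pi)$. Give the vertices independent uniform times $U_v\in[0,1]$ and reveal $V\setminus Q$ in this order. At the turn of $v$, we reveal whether $v\in R$. If it is, we also reveal $T_v$ and the true patterns, in $\cH[R]$, of the edges it forms with earlier vertices of $R\setminus Q$. The revealed information is always a state, and each $v\in R\setminus Q$ enters by a move whose weight $\lambda_v$ is almost surely positive.

Predict each move with probability equal to its weight, and predict $v\notin R$ with probability $1-\bar\lambda_v$. Entropy is at most the expected logarithmic loss of any prediction, and $\bar\lambda_v=O_\eta(p)$. Hence~\eqref{eq:chain} gives
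\begin{equation}\label{eq:predict}
I_p(R)\ge M+\Ex\sum_{v\in R\setminus Q}\log\frac{\lambda_v}p-\Ex\sum_{v\notin Q}\bar\lambda_v-o(M).
\end{equation}

We evaluate the first sum using Lemma~\ref{lem:tele}. Given $\cF$, the edge $e$ appears with pattern $a$ with intensity $ru^{r-1}\pi_e(a)\,du$. The vertex $v$ enters with type $T$ with intensity $(\mu_v(T)-\eta p)\,du$, and the missing $\eta p$ causes a total error of $O(\eta\log(1/\eta)M)$. The last sum in~\eqref{eq:tele} is $O(|R\cap Q|)$. The last sum in~\eqref{eq:action} is at least $-\sum\sqrt{m(m-b)}$, whose expectation is $-O(\sqrt\eta M)-o(M)$ by Cauchy--Schwarz. Therefore
\begin{equation}\label{eq:first}
\Ex\sum_{v\in R\setminus Q}\log\frac{\lambda_v}p\ge\Ex\Big[\cI(\mu,\pi)-M+\sum_vq_v\Big]-O(\sqrt\eta M)-o(M).
\end{equation}

\begin{claim}\label{clm:mass}
$\Ex\sum_{v\notin Q}\bar\lambda_v\le\Ex\sum_vq_v+O(\eta M)+o(M)$.
\end{claim}

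\begin{proof}
Fix $v\notin Q$ and condition on $U_v=u$. Let $S$ be the set of earlier vertices of $R\setminus Q$, and let $E$ be the set of edges $e\ni v$ with $e\setminus v\subseteq S$. If $e_1,\dots,e_\ell\in E$ form a star, let $\lambda(e_1,\dots,e_\ell)$ be the sum of~\eqref{eq:rule} over all types and patterns, computed as if $E$ consisted of these edges. Otherwise, let it be zero. This quantity is $p$ times a function that is linear in the vacancy vector of each leaf. The coefficients are $O_\eta(1)$ and are determined by $\cF$ and $u$. By Bonferroni's inequalities, for every even $\kappa$,
\begin{equation}\label{eq:bonf}
\bar\lambda_v\le\sum_{\ell\le D}\ \sum_{l\le\kappa}\frac{(-1)^l}{\ell!\,l!}\sum_{(e_1,\dots,e_{\ell+l})}\lambda(e_1,\dots,e_\ell),
\end{equation}
where the inner sum is over sequences of distinct edges of $E$.

Consider a sequence of at most $D+\kappa$ distinct edges at $v$ whose other vertices lie in $R$. Call it \emph{good} if $v\notin R$ and the sequence, together with all edges of $\cH[R]$ that meet it, forms a tree disjoint from $Q$. The expected number of other sequences is $O_\kappa(p+\xi+1/t)=o(1)$. This follows from Claim~\ref{clm:spread} with $s=0$, Lemma~\ref{lem:count}, and the independence of $Q$ and $R$. So the terms for these sequences may be altered at a total cost of $o(M)$.

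For a good sequence, average over the times. Each leaf precedes $v$ with probability $u$. Given this, each edge of $\cH[R]$ at that leaf is complete before time $u$ with probability $u^{r-1}$. These events involve disjoint sets of vertices. We may therefore replace $\one\{w\in S\}$ by $u\one\{w\in R\}$ and $i_w$ by $(1-u^{r-1})k_{T_w}$, and then sum over all stars.

Each term is now a linear combination of products $\prod_iY_{w_i}(T^i)$, with coefficients $O_\eta(p)$ determined by $\cF$ and $u$. By Lemma~\ref{lem:key}, replacing these products by $\prod_i\mu^\circ_{w_i}(T^i)$ changes the expected sum over all $v$ by $o(M)$. By Lemma~\ref{lem:count}, so does extending the sums from stars to all sequences of edges at $v$. The sum over $l$ has then become a partial sum of an exponential series with bounded argument. Letting $\kappa\to\infty$ after $n\to\infty$, we obtain
\[
\Ex\sum_{v\notin Q}\bar\lambda_v\le\Ex\sum_v\int_0^1\sum_{T,j}\beta_v(T,j)\,du+o(M),
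\]
where $\beta_v$ is given by~\eqref{eq:beta} with $\hat q_w=uq_w^\circ$ and $\hat o_w=u(1-u^{r-1})m_w^\circ\le u\,o_w$. The exponential factor in~\eqref{eq:beta} is $1+O(\eta)$. Further, $\hat b_v\le u^{r-1}b_v=m_v-o_v$. The binomial theorem now gives $\sum_j\beta_v(T,j)\le(1+O(\eta))\mu_v(T)$.
\end{proof}

Substituting~\eqref{eq:first} and Claim~\ref{clm:mass} into~\eqref{eq:predict} yields
\[
I_p(R)\ge\Ex\,\cI(\mu,\pi)-O(\sqrt\eta M)-o(M).
\]
The expected distance between $(\mu,\pi)$ and $(\mu',\pi')$ is $O(\eta M)+o(M)$. Since $\eta$ is arbitrary, Lemma~\ref{lem:cont}(1) gives~\eqref{eq:goal}. \qed

\section{The lower bound}\label{sec:low}

The zero profile has cost $M$ and $F\le0$, so only profiles of cost $O(M)$ matter in~\eqref{eq:main}. The next statement therefore completes the proof of Theorem~\ref{thm:main}.

\begin{prop}\label{prop:low}
Every sequence of subprofiles with cost at most $O(M)$ and deficiency $o(M)$ satisfies
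\[
\log Z\ge MF(\chi(\mu))-\cI(\mu,\pi)-o(M).
\]
\end{prop}

\subsection{Preliminaries}

The first lemma is the hypergraph version of an observation from~\cite{BC}.

\begin{lemma}\label{lem:decode}
Suppose that, in some state, no vertex within distance $h$ of $v$ has a vacancy. Then the declared type of $v$ and the patterns of the edges at $v$ are the true ones.
\end{lemma}

\begin{proof}
Write $\cG=\cH[S]$, and let $t^f_x$ be the tree that the pattern on $f$ assigns to $x$. Suppose that $w$ has no vacancy. Then $T_w$ is obtained by attaching to a root, for each edge $f\ni w$, an edge that carries the trees $t^f_x$ with $x\in f\setminus w$. Further, $t^e_w$ is obtained from this by omitting $f=e$ and truncating at depth $h-1$.

Now let $w\ne v$ be a vertex of the tree $B_h(\cG,v)$ and let $e$ be its parent edge. Induction on $l$ shows that $t^e_w$ agrees with $B_l(\cG-e,w)$ up to depth $l$, for all $l\le h-\operatorname{dist}(v,w)$. Apply this to the neighbours of $v$ with $l=h-1$, and then apply the first paragraph to $v$.
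\end{proof}

Fix a constant $C$ and let $R^+$ be the $Cp$-random subset of $V$. Let $\TT_v$ be the following random tree, whose vertices have \emph{locations} in $V$. The root is located at $v$. A vertex located at $w$ has, independently for each $e\ni w$, a Poisson number of child edges with mean $(Cp)^{r-1}$. The other vertices of each such edge are located at the elements of $e\setminus w$.

\begin{lemma}\label{lem:local}
For fixed $\ell$, the total variation distance between $B_\ell(\cH[R^+\cup v],v)$ and the first $\ell$ generations of $\TT_v$, with locations included, is $o(1)$ uniformly in $v$.
\end{lemma}

\begin{proof}
The first $\ell$ generations of $\TT_v$ have bounded expected size. As $p^{r-1}\Delta_2=O(p)$, their locations are distinct with probability $1-o(1)$. They form a given subtree $\cC$ of $\cH$ with probability
\[
(Cp)^{|V(\cC)|-1}\exp\Big(-(Cp)^{r-1}\sum_w\deg_\cH w\Big),
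\]
where $w$ runs over the vertices of $\cC$ at depth less than $\ell$. By Lemma~\ref{lem:count}, the trees $\cC$ of bounded size that are not induced in $\cH$ have total probability $o(1)$.

Let $\cC$ be induced and of bounded size. By Harris's inequality, $B_\ell(\cH[R^+\cup v],v)=\cC$ with probability at least
\[
(Cp)^{|V(\cC)|-1}\prod_f\big(1-(Cp)^{|f\setminus V(\cC)|}\big),
\]
where $f$ runs over the edges outside $\cC$ that contain one of the vertices $w$. The edges with between $2$ and $r-1$ vertices in $\cC$ contribute a factor $1-o(1)$. So this probability is at least $1-o(1)$ times the previous one, which suffices.
\end{proof}

\subsection{The process}

Let $(\mu,\pi)$ be a padded subprofile. Give the vertices independent uniform times $U_v\in[0,1]$ and start from the empty state. At time $U_v$, perform each move that adds $v$ with probability equal to its weight, and otherwise discard $v$. Let $S$ be the final set.

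\begin{lemma}\label{lem:process}
The following hold up to errors whose total variation, summed over all indices, is $o(M)$.
\begin{enumerate}
\item The vertex $v$ enters with type $T$ with intensity $\mu_v(T)\,du$.
\item The edge $e$ appears with pattern $a$ with intensity $ru^{r-1}\pi_e(a)\,du$.
\item The final vacancies satisfy $\Ex[\one\{v\in S\}\,i_v]=m_v-b_v$.
\end{enumerate}
Moreover, the number of vertices of each declared type differs from its mean by $o(M)$ in expectation.
\end{lemma}

\begin{proof}
Since $\bar\lambda_v\le Cp$, we may first sample $R^+$ and then let each of its vertices perform each move with probability $\lambda/(Cp)$. In this form, the rule also makes sense on $\TT_v$, with $\mu$ and $\pi$ evaluated at locations.

\emph{Reduction to the tree.} Away from short cycles, the move of a vertex is determined by its own randomness and by the moves of earlier vertices within distance two. Consider a chain of such dependencies in $\TT_v$ that starts at depth at most one and reaches depth at least $2l$. Let $v_0,v_1,\dots$ be the path from the root to its last vertex. For $1\le i\le l$, let $x_i$ be the first vertex of the chain in the subtree rooted at $v_{2i}$. Then $x_i$ is $v_{2i}$ or a child of $v_{2i}$, so the $x_i$ are distinct, and their times decrease. The expected number of choices of $v_0,\dots,v_{2l}$ and $x_1,\dots,x_l$ is $e^{O_C(l)}$. Hence such a chain exists with probability at most $e^{O_C(l)}/l!$.

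It follows that the process on $\TT_v$ is well defined. Also, with probability tending to one as $l\to\infty$, the history of the root is determined by the first $\ell=2l+h+2$ generations, whatever lies beyond them. By Lemma~\ref{lem:local}, it suffices to prove that (1)--(3) hold exactly at the roots of the trees $\TT_v$, with probabilities multiplied by $Cp$.

\emph{Concentration.} By the same argument, the number of vertices of declared type $T$ is, in expectation, within $\delta M$ of a sum of indicators, one for each $v\in R^+$, that depend only on the randomness in $B_\ell(\cH[R^+],v)$. Here $\delta\to0$ as $\ell\to\infty$. Resampling the randomness of a vertex $w$ affects this sum only if $w\in R^+$ before or after, which has probability $O_C(p)$. The change is at most the number of vertices of $B_\ell(\cH[R^+\cup w],w)$, which has bounded second moment by Lemma~\ref{lem:count}. By the Efron--Stein inequality, the sum has variance $O_{C,\ell}(M)$. This proves the last assertion.

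\emph{The process on the tree.} Let $g_v(T,i;u)$ be $Cp$ times the probability that, at time $u$, the root of $\TT_v$ is present with type $T$ and vacancies $i$. An edge has no effect before the time of its last vertex. So if the root has time $u$, then the subtrees of its children evolve until then as independent copies of the trees $\TT_w$. The edges that the root would create thus form the Poisson process considered before~\eqref{eq:beta}, and the root enters with intensity $\beta_v(T,j)\,du$.

After entering, the root gains an edge at time $u$ only through a child edge whose last vertex $x$ has time $u$. These edges arrive as a Poisson process in $u$, with subtrees independent of the past of the root. In~\eqref{eq:rule}, the additional edge at $x$ multiplies $k_T!/(k_T-j)!$ by $(k_T-j)(a_x)$. Hence each vacancy of label $\alpha$ at the root is filled at rate
\[
\kappa_v(\alpha)=\sum_{e\ni v}\sum_{a:\,a_v=\alpha}\frac{\pi_e(a)}{\prod_{w\in e}o_w(a_w,u)}\sum_{x\in e\setminus v}\Big(\sum_{T,j}\beta_x(T,j)\,(k_T-j)(a_x)\Big)\prod_{w\in e\setminus\{v,x\}}\hat o_w(a_w).
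\]
Consequently, $g$ vanishes at $u=0$ and satisfies
\[
\partial_ug_v(T,i)=\beta_v(T,k_T-i)+\sum_\alpha\kappa_v(\alpha)\Big((i(\alpha)+1)\,g_v(T,i+\one_\alpha)-i(\alpha)\,g_v(T,i)\Big).
\]
This is a finite system with a smooth right-hand side, so its solution is unique. We claim that it is $g_v=u\gamma_v$, where
\[
\gamma_v(T,i;u)\coloneqq\mu_v(T)\prod_\alpha\Pr\Big(\mathrm{Bin}\big(k_T(\alpha),\,o_v(\alpha,u)/m_v(\alpha)\big)=i(\alpha)\Big).
\]
Indeed, this choice gives $\hat q=uq$, $\hat o=uo$, and $\hat b=u^{r-1}b=m-o$. By~\eqref{eq:beta}, we get $\beta_v(T,k_T-i)=\gamma_v(T,i)$. Therefore $\kappa_v=(r-1)u^{r-2}b_v/o_v=-\partial_u\log o_v$. Filling vacancies independently at this rate transforms $\gamma_v(\cdot\,;u)$ into $\gamma_v(\cdot\,;u')$ for $u'>u$. So the right-hand side of the equation is $\gamma_v+u\,\partial_u\gamma_v$, as required.

Statements (1) and (3) follow at once. Further, $\sum_{T,j}\beta_v(T,j)j(\alpha)=\hat b_v(\alpha)$, and the edges of label $\alpha$ created by $v$ are distributed in proportion to the summands of $\hat b_v(\alpha)$. Thus $v$ creates $e$ with pattern $a$ with intensity $u^{r-1}\pi_e(a)\,du$. Summing over $v\in e$ gives (2).
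\end{proof}

\subsection{The argument}

\begin{proof}[Proof of Proposition~\ref{prop:low}]
Fix a small $\eps>0$. By Lemma~\ref{lem:cont}, we may first truncate and then pad the subprofile, increasing its cost by at most $\eps M$ and changing its census by at most $\eps$. We may thus assume that $(\mu,\pi)$ is padded, has deficiency at most $\eps M$, and satisfies $\sum_vq_v=O(M)$ with a constant independent of $\eps$. Run the process and let $\omega$ be the final state.

Call $v\in S$ \emph{bad} if some vertex within distance $h$ of $v$ has a final vacancy. By Lemma~\ref{lem:process}(3), the expected number of bad vertices is $O(\eps M)$. Lemmas~\ref{lem:decode} and~\ref{lem:process} now give
\begin{equation}\label{eq:census}
\Ex\|\chi_h(S)-\chi(\mu)\|=O(\eps).
\end{equation}
Given $S$, the state $\omega$ is determined by the set of bad vertices and $O(1)$ bits for each of them. As $\Ex|S|=O(M)$, it follows that $\Ent(\omega\mid S)=O(\sqrt\eps M)$.

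Given the times, the probability of $\omega$ is $\prod_{v\in S}\lambda_v\prod_{v\notin S}(1-\bar\lambda_v)$. Since $\bar\lambda_v=o(1)$ and $\sum_v\Ex\bar\lambda_v=\Ex|S|$, we get
\[
\Ent(\omega)\ge\Ent(\omega\mid U)=-\Ex\sum_{v\in S}\log\lambda_v+\Ex|S|+o(M).
\]
By~\eqref{eq:Ip}, therefore,
\[
I_p(S)\le M-\Ex|S|+\Ex\sum_{v\in S}\log\frac{\lambda_v}p+O(\sqrt\eps M).
\]
We apply Lemmas~\ref{lem:tele} and~\ref{lem:process} and drop the last terms of~\eqref{eq:tele} and~\eqref{eq:action}, which are nonpositive. The functions $\sigma_v$ are bounded, and the functions $\sigma_e$ are bounded from above. To handle the errors in Lemma~\ref{lem:process}, replace $\pi_e(a)$ by $\max\{\pi_e(a),\eps p^r\}$ inside $\sigma_e$. This makes $\sigma_e$ bounded and increases~\eqref{eq:action} by $O(\eps M)$. As $\Ex|S|=\sum_vq_v+o(M)$, we conclude that
\[
I_p(S)\le\cI(\mu,\pi)+O(\sqrt\eps M).
\]
Substitute this and~\eqref{eq:census} into~\eqref{eq:gibbs}, and let $\eps\to0$.
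\end{proof}

\section{Applications}\label{sec:apps}

From now on, $R$ is again the $p$-random set and $\cG=\cH[R]$. The following lemma uses the standard disjointness argument of Erd\H{o}s and Tetali~\cite{ET}.

\begin{lemma}\label{lem:prune}
Suppose that $(\cH,p)$ is tree-like. Fix $h$, $C$, and $\delta\in(0,1)$, and let $n$ be large.
\begin{enumerate}
\item With probability at least $1-e^{-CM}$, all cycles of length at most $2h$ in $\cG$ can be destroyed by deleting at most $\delta M$ vertices.
\item If $D$ is a large enough constant, then, with probability at least $1-e^{-CM}$, the set $R$ can be made tame by deleting at most $\delta M$ vertices.
\item For every family $\mathcal S$ of sets, the probability that $R$ can be turned into a member of $\mathcal S$ by deleting at most $\delta M$ vertices is at most $(2e/\delta)^{\delta M}\,\Pr(R\in\mathcal S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
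Consider a family of configurations with at most $w$ vertices each, of which $\cG$ contains at most $\zeta M$ in expectation. The probability that $\cG$ contains $l=\lceil\delta M/(2w)\rceil$ vertex-disjoint ones is at most $(\zeta M)^l/l!\le(2e\zeta w/\delta)^l$. Otherwise, deleting a maximal disjoint collection destroys all of them and removes at most $\delta M/2$ vertices.

For short cycles, $w=O(1)$ and $\zeta=o(1)$, by Lemma~\ref{lem:count}. For stars with $D+1$ edges, $w\le r(D+1)$ and $\zeta\le K^{D+1}/(D+1)!$, so the bound is $\exp(-\Omega(\delta M\log D))$. This proves (1) and (2). For (3), use $\sum_{j\le\delta M}\binom{|V|}j\big(\frac p{1-p}\big)^j\le(2e/\delta)^{\delta M}$.
\end{proof}

Next, we pass to the limit in Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:limit}
In the settings of Theorems~\ref{thm:ldp} and~\ref{thm:expander}, the underlying pair $(\cH,p)$ is tree-like and, for all $h$, $D$, and $F$,
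\[
\frac1M\log Z\to\sup\big\{F(y)-\Phi_h(y):y\in[0,\infty)^{\cT}\big\}.
\]
\end{lemma}

\begin{proof}
\emph{Subgraphs.} Let $\cH$ be the hypergraph of copies of $H$ on the vertex set $E(K_n)$. It is regular, and $p^{r-1}\Delta_1\to d$. A copy of $H'\subseteq H$ with $j$ edges lies in $O(n^{v_H-v_{H'}})$ copies of $H$. For $2\le j\le r-1$, this is $o(p^{j-r})$ by strict $2$-balance. Further, $H$ has minimum degree at least two, so any $r-1$ edges of a copy span all of its vertices. Hence $\Gamma=O(n^{v_H-3})=o(\Delta_1)$.

An $L$-bounded profile defines a step profile on $n$ equal intervals. Put $W_T=\mu_v(T)/p$ on the two boxes that correspond to $v\in E(K_n)$. Put $P_a=2rn^{v_H-2}\pi_e(a)/(p|\Aut(H)|)$ on the boxes that correspond to embeddings of $H$ with image $e$. Put zero on all boxes with a repeated interval. The consistency condition holds exactly, the census is $(1-1/n)\chi(\mu)$, and the cost~\eqref{eq:stepcost} is $\cI(\mu,\pi)/M+o(1)$. Theorem~\ref{thm:main} now gives the upper bound.

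Conversely, fix a step profile supported on $\cT$ and place the vertices of $K_n$ evenly in $[0,1]$. Put $\mu_v(T)=pW_T$ and $\pi_e(a)=(1-\kappa/n)pP_a/\Delta_1$, evaluated at the corresponding points. Then $b_v=(1-\kappa/n)(1+O(1/n))m_v$. For a large constant $\kappa$, this is a subprofile with deficiency $O(M/n)$. Its census and its cost divided by $M$ converge to those of the step profile. Proposition~\ref{prop:low} gives the lower bound.

\emph{Expanders.} Let $\cH$ be the graph itself. Its average codegree is $\Delta(\Delta-1)/(n-1)=o(\Delta)$, so $M\to\infty$ and the pair is tree-like. If $m_\alpha=m_{\bar\alpha}$ for all $\alpha$, consider the profile with $\mu_v=py$ that gives weight $pm_\alpha/\Delta$ to the pattern with labels $(\alpha,\bar\alpha)$ on every edge. Its cost is exactly $M\Phi_h(y)$.

Conversely, consider an $L$-bounded profile with census $y$. The total weight of the patterns with labels $(\alpha,\bar\alpha)$, over all ordered edges, equals both $Mm_\alpha$ and $Mm_{\bar\alpha}$. The expander mixing lemma gives
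\[
\sum_eq_e=\Big(\frac c2\|y\|^2+o(1)\Big)M
\qquad\text{and}\qquad
\sum_{(v,w):\,vw\in\cH}m_v(\alpha)m_w(\bar\alpha)=\big(cm_\alpha^2+o(1)\big)M.
\]
Apply convexity to the first sum in~\eqref{eq:cost} and the log-sum inequality to the last. Since $m\log(1+\delta/m^2)\to0$ uniformly in $m>0$ as $\delta\to0$, we get $\cI(\mu,\pi)\ge M\Phi_h(y)-o(M)$.
\end{proof}

Taking $F=0$ shows that $\Phi_h\ge0$. Now take $F=-C\operatorname{dist}(\cdot,\cY)$ or $F=-C\|\cdot-y\|$, and let $C\to\infty$. For all $\cY\subseteq\RR^\cT$, $y\in[0,\infty)^\cT$, and $\delta>0$, we obtain
\begin{align}
\limsup_{n\to\infty}\frac1M\log\Pr\big(R\text{ tame},\ \chi_h(R)\in\cY\big)&\le-\inf\big\{\Phi_h(y'):y'\in\RR^\cT,\ \operatorname{dist}(y',\cY)\le\delta\big\},\label{eq:U}\\
\liminf_{n\to\infty}\frac1M\log\Pr\big(R\text{ tame},\ \|\chi_h(R)-y\|<\delta\big)&\ge-\Phi_h(y).\label{eq:L}
\end{align}

\begin{proof}[Proof of Theorem~\ref{thm:ldp}]
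The lower bound follows from~\eqref{eq:L}, since every $y$ with $\Phi_h(y)<\infty$ is supported on some $\cT(h,D)$.

For the upper bound, fix $h$, $C$, and a small $\delta$. Choose $D$ so that $\rho$ gives mass less than $\delta$ to the hypergraphs with a vertex of degree above $D$ within distance $h$ of the root. Suppose that $\|\chi_{h+1}(\cG)-\rho_{h+1}\|<\delta$. Then at most $2\delta M$ vertices of $\cG$ are within distance $h$ of a vertex of degree above $D$. Deleting all vertices of degree above $D$ thus changes $\chi_h$ by at most $4\delta$.

The degrees are now bounded. By Lemma~\ref{lem:prune}(1), outside an event of probability $e^{-CM}$, we can destroy the short cycles while deleting at most $\delta M$ further vertices and changing $\chi_h$ by at most $\delta$. We arrive at a tame set whose census is within $6\delta$ of $\rho_h$. By Lemma~\ref{lem:prune}(3) and~\eqref{eq:U},
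\[
\limsup_{n\to\infty}\frac1M\log\Pr\big(\|\chi_{h+1}(\cG)-\rho_{h+1}\|<\delta\big)\le\max\Big\{-C,\ O\big(\delta\log\tfrac1\delta\big)-\inf_{\|y-\rho_h\|\le7\delta}\Phi_h(y)\Big\}.
\]
Let $C\to\infty$ and $\delta\to0$. The events in the theorem decrease with $h$, so the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The lower bound follows from~\eqref{eq:L}, as $\phi$ is bounded on each $\cT(h,D)$.

For the upper bound, fix $C$ and a small $\delta$. Outside an event of probability $2e^{-CM}$, we have $|R|\le C'M$ for some $C'=C'(C)$, and $R$ can be made tame by deleting at most $\delta M$ vertices. From the tame set, delete also the $\lceil\delta M\rceil$ vertices with the largest values of $\phi$, or all vertices if there are fewer. Since $\phi$ is nonnegative and increasing, the event $X\le tM$ forces the census $y$ of the remaining set to satisfy $\sum_T\phi(T)y_T\le(1-\delta/C')t$. Apply Lemma~\ref{lem:prune}(3) and then~\eqref{eq:U}, with an enlargement so small that $\sum_T\phi(T)y'_T<t$ throughout it. Finally, let $\delta\to0$ and $C\to\infty$.
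\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:expander}]
The proof of Theorem~\ref{thm:ldp} applies verbatim and gives the weak large deviation principle. It remains to check exponential tightness~\cite[Lemma~1.2.18 and Theorem~4.1.11]{DZ}.

Let $l=\lceil\eps M\rceil$. The probability that some set of at most $\delta M$ vertices of $\cG$ has $l$ external neighbours in $\cG$ is at most
\[
\sum_{j\le\delta M}\frac{M^j}{j!}\cdot\frac{(\delta M\Delta p)^l}{l!}\le e^M(ec\delta/\eps)^l.
\]
This is less than $e^{-CM}$ when $\delta$ is small in terms of $\eps$ and $C$. Apply this $h$ times, starting from the set deleted in Lemma~\ref{lem:prune}(2). We see that, for all $h$, $\eps$, and $C$, there are $D$ and $C'$ such that the following holds with probability at least $1-e^{-CM}$: we have $|R|\le C'M$, and all but $\eps M$ vertices have their neighbourhood in the finite set $\cT(h,D)$. So each $\chi_h(\cG)$ is exponentially tight in $\ell^1$, and hence so is the sequence of all of them in the product topology.
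\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Take $H=K_3$, $h=1$, and $D=k$, so that $d=c^2$ and the types are the degrees $0,\dots,k$. Let $\gamma=\tau^{-1/3}$. The step profile with $W_k=\gamma^{-2}\one_{[0,\gamma]^2}$ and $P=k\gamma^{-3}\one_{[0,\gamma]^3}$, and with all other $W_j$ zero, has the cost stated in the theorem. By~\eqref{eq:L}, this gives the lower bound on the probability.

By Lemma~\ref{lem:prune} and~\eqref{eq:U}, it remains to bound from below the cost of step profiles with $\int W_k=1+o(1)$ and $\int W_j=o(1)$ for $j<k$. Write $m=k\sigma U$ and $P=k\sigma f$, where $\int U=1$ and $\sigma=1+o(1)$. Then $f$ is a symmetric probability density on $[0,1]^3$ whose two-dimensional marginals equal $U$. Also, $\sigma U\le W$ and $\int(W-\sigma U)=o(1)$. Let $\Pi(z)=U(z_1,z_2)U(z_1,z_3)U(z_2,z_3)$, and put
\[
A=\int U\log U\ge0,\qquad t=\int\Pi,\qquad J=\int f\log\frac f\Pi=\int f\log f-3A.
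\]
The log-sum inequality, the superadditivity of $x\log x$, and Jensen's inequality give
\[
\sum_j\int W_j\log W_j\ge\int W\log W-o(1)\ge\sigma A-o(1).
\]
Hence the cost~\eqref{eq:stepcost} is at least
\[
\log k!+\frac\sigma3\big(3A+kJ+c^2\sigma^2t\big)+\frac k3\big(2-\log(c^2k^2)\big)-o(1).
\]
Jensen's inequality gives $J\ge-\log t$. Shearer's inequality gives $2\int f\log f\ge3A$, that is, $3A+2J\ge0$. Therefore
\[
3A+kJ\ge\max\{-k\log t,\ -(k-2)\log t\}.
\]
The function $c^2t+\max\{-k\log t,-(k-2)\log t\}$ is convex. Since $c^2\le k$, it is nonincreasing on $(0,1]$, and its minimum is attained at $t=\tau$. The minimum depends continuously on $c$, so the factors $\sigma$ contribute only $o(1)$. This gives the claimed value.
\end{proof}

\end{document}
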